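\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Blow-up for the semigeostrophic equations]{A blow-up result for the periodic\\ semigeostrophic equations\\ with a stirring of class $C^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$ we construct smooth solutions of the periodic semigeostrophic equations, in two and three dimensions, which break down in finite time under an external stirring that is arbitrarily small in $C^k$ of space and time. The initial data are of class $C^\infty$, and the dual density stays between two positive constants.
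\end{abstract}

\maketitle

\section{Introduction}

The semigeostrophic equations are a classical model for the formation of fronts in rapidly rotating flows \cite{HB,Cu}. On the torus $\T^2=\R^2/\Z^2$, and in the presence of an external stream function $g$, they read
\begin{equation}\label{eq:phys}
\begin{cases}
\partial_t\nabla P_t+\nabla^2P_t\,u_t=J(\nabla P_t-x)+J\nabla g_t(\nabla P_t)\\
\nabla\cdot u_t=0,
\end{cases}
\qquad J:=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
The unknowns are the periodic velocity $u_t$ and the geopotential $P_t$, a convex function such that $P_t-|x|^2/2$ is periodic. The usual system corresponds to $g=0$. If $P_t^*$ is the convex conjugate of $P_t$, the image $\rho_t$ of the Lebesgue measure under $\nabla P_t$ solves the \emph{dual problem}
\begin{equation}\label{eq:dual}
\begin{cases}
\partial_t\rho_t+\nabla\cdot\big((U_t+J\nabla g_t)\rho_t\big)=0\\
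U_t(y)=J(y-\nabla P^*_t(y))\\
\det\nabla^2P_t^*=\rho_t.
\end{cases}
\end{equation}
So $g$ stirs the density by a prescribed divergence-free field. It does not change the values of $\rho_t$ along trajectories.

For $g=0$, global weak solutions of \eqref{eq:dual} were found by Benamou and Brenier \cite{BB}. Ambrosio, Colombo, De Philippis and Figalli converted them into global weak solutions in physical space, on $\T^2$ in \cite{ACDF1} and in three dimensional convex domains in \cite{ACDF2}. Loeper \cite{Lo} proved that a positive H\"older continuous density on the torus generates a unique H\"older continuous solution for a short time; see also \cite{Ar} for the lifespan of small solutions.

These results leave open whether smooth periodic solutions stay smooth. The question is suggested by the two dimensional Euler equations, which are obtained from \eqref{eq:dual} by linearizing the determinant (see \cite{Lo,Fi}). For Euler a bounded vorticity gives a log-Lipschitz velocity, so the vorticity remains H\"older continuous for all times \cite{Yu}. That argument is not affected by a stirring $g\in C^2$.

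For the Monge-Amp\`ere equation the log-Lipschitz estimate is false \cite{Wa}, and the Hessian can be as large as a power of the H\"older norm of the right-hand side \cite{FJM}. These examples are static, however. To produce a singularity, a density which is initially smooth must be rearranged at infinitely many scales in finite time. A regular stirring cannot do this alone, since its flow is Lipschitz. We show that the semigeostrophic velocity can do it, with the help of a very small and very regular stirring. We know of no earlier published example of this kind. The classical fronts of \cite{HB} form on a rigid boundary.

\begin{definition}
A \emph{smooth solution} of \eqref{eq:dual} on $[0,T)$ is a pair $(\rho,P^*)$ of class $C^\infty$ in $\R^2\times[0,T)$ which solves \eqref{eq:dual} pointwise, with $\rho_t>0$, $P_t^*$ convex, and $P_t^*-|y|^2/2$ periodic.
\end{definition}

Our main result is the following.

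\begin{theorem}\label{thm:main}
For every integer $k\ge2$ there exists $\Gamma>1$ with the following property. For every $\e_0>0$ there exist a time $T\in(0,\e_0)$, a probability density $\rho_0\in C^\infty(\T^2)$, and a function $g\in C^k(\T^2\times\R)$, of class $C^\infty$ for $t<T$, such that
\[
\tfrac12\le\rho_0\le\Gamma,\qquad \|g\|_{C^k(\T^2\times\R)}\le\e_0,
\]
and \eqref{eq:dual} has a smooth solution on $[0,T)$ starting from $\rho_0$ with
\[
\int_0^T\|\nabla^2P_t^*\|_{L^\infty}\,dt=\infty,\qquad
\sup_{t<T}\|\rho_t\|_{C^{0,\beta}}=\infty\quad\text{for every }\beta\in(0,1].
\]
\end{theorem}

\begin{remark}
The field $u_t=[\partial_t\nabla P_t^*+\nabla^2P_t^*(U_t+J\nabla g_t)]\circ\nabla P_t$ gives a smooth solution of \eqref{eq:phys} on $[0,T)$. Since $1/\Gamma\le\det\nabla^2P_t\le2$, the Hessian of $P_t$ is unbounded as $t\uparrow T$ and uniform convexity is lost. The potential $P_t^*(y_1,y_2)+y_3^2/2$ gives the same statement for the three dimensional dual system on $\T^3$.
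\end{remark}

\begin{remark}
We do not settle the case $g=0$. We also do not obtain $g\in C^\infty$ up to time $T$, because our $\Gamma$ tends to infinity with $k$. The theorem does show that no proof of global regularity can be stable under $C^k$ stirring, for any $k$. Note that $g$ is regular as a function of the dual variable. In \eqref{eq:phys} it acts as a small nonlinear term of class $C^{k-1}$.
\end{remark}

In our example the density equals $\Gamma$ on a very thin filament and $1$ around it. The filament carries pairs of concentrated masses at the scales $\ell^i$, where $\ell$ is small. The proof has three ingredients.

First, if two masses at distance of order $\ell$ are brought to the same height, the Hessian between them increases by more than any power of $\ell^{-1}$, provided $\Gamma$ is large enough (Lemma~\ref{lem:gain}). After aligning $i$ pairs, the potential has a section of size $\ell^i\times\ell^{pi}$, with $p$ as large as we like. To act inside this section, the stirring needs only an amplitude of order $\ell^{pi}$.

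Second, the section persists for a time $\ell^{8i}$, with an exponent independent of $p$ and $\Gamma$ (Proposition~\ref{prop:time}). The stirring therefore varies on scales of space and time much larger than its amplitude, and this makes it small in $C^k$.

Third, the semigeostrophic shear inside the section is strong enough to redistribute the mass along the filament during this time. It creates new pairs at smaller scales, without diluting the density (Proposition~\ref{prop:stage}).

Let us indicate what we borrow. Building a singularity in infinitely many stages, with a regular force, is the approach of C\'ordoba and Mart\'inez-Zoroa \cite{CM} for the porous media equation; see \cite{ABC,Zh} for later developments. Those works amplify oscillations of small amplitude, which we do not use. Time derivatives of the potential were estimated through the linearized Monge-Amp\`ere equation in \cite{ACDF1,ACDF2,Le}, and the partial Legendre transform of that equation appears in \cite{LW}. Producing a diffeomorphism by two short impulses separated by a free motion is a known device in control theory, see for instance \cite{BP}.

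\section{Estimates for optimal transport maps in the plane}\label{sec:MA}

We fix $k$ and set $K:=40(k+1)$ and $p:=3K$. We shall choose, in this order, small absolute constants $\delta$ and $M$, and a small $\ell=\ell(k)$. We then put
\[
d:=\ell/M,\qquad m:=M\ell^{p+1},\qquad \eta:=\ell^{p+2},\qquad \Gamma:=1+\eta^{-3},\qquad L:=100\,\ell^{-p}.
\]
The letter $C_0$ denotes absolute constants, independent of all these parameters. The positive constants $C,c,\gamma$, and those implicit in $O(\cdot)$, may depend on $k$. We write $Q_r:=(-r,r)^2$ and
\[
\|f\|_r:=\inf_{\lambda\in\R}\frac1{|Q_r|}\int_{Q_r}|f-\lambda|.
\]
Finally $\varphi_r$ is a standard nonnegative radial mollifier supported in $B_r$.

By a \emph{density} we mean a smooth even function $\rho:\R^2\to[1/2,\Gamma]$ of mean one, periodic with respect to a rotated copy of $L\Z^2$. Its \emph{potential} is the convex function $\Phi$, unique up to a constant, such that $\det\nabla^2\Phi=\rho$ and $\Phi-|y|^2/2$ is periodic. It is smooth and even, and $|\nabla\Phi-y|\le L$, see \cite{Co,Ca}. We use the partial Legendre transform
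\[
v(z):=\sup_{y_2}\big(z_2y_2-\Phi(z_1,y_2)\big),
\]
and regard any function of $y$ as a function of $z=(y_1,\partial_2\Phi(y))$. One has
\begin{equation}\label{eq:leg}
y=(z_1,\partial_2v),\qquad\nabla\Phi=(-\partial_1v,z_2),\qquad\partial_{11}v+\rho\,\partial_{22}v=0 .
\end{equation}
The function $v$ is even, concave in $z_1$ and convex in $z_2$. It differs from $v_0(z):=(z_2^2-z_1^2)/2$ by a function with the same periods as $\rho$. By \eqref{eq:leg},
\[
-\Delta v=\nu:=(\rho-1)\,\partial_{22}v ,
\]
and $\nu\,dz$ is the image of $(\rho-1)\,dy$ under $y\mapsto z$. This map preserves the first coordinate.

Moreover $\partial_2v$ is annihilated by the uniformly elliptic operator
\[
\mathcal Lf:=\partial_{11}f+\partial_2(\rho\,\partial_2f).
\]
Hence it satisfies the interior H\"older estimate \cite[Theorem 8.22]{GT} with some exponent $\gamma\in(0,1)$, and the interior $W^{1,q}$ estimate of Meyers \cite{Me} with some $q>2$.

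If $N$ is the logarithmic potential of a nonnegative measure $\nu'$, so that $-\Delta N=\nu'$, then
\begin{equation}\label{eq:pot}
\|N\|_r\le C_0\,\nu'(\R^2),\qquad
\big|\nabla_{z,r}^a(\nabla N*\varphi_r)(z)\big|\le C(a)\int\frac{d\nu'(z')}{(|z-z'|+r)^{a+1}} .
\end{equation}

\begin{lemma}[Stability in $L^1$]\label{lem:L1}
If $\rho,\tilde\rho$ are densities with the same periods, then $\|\tilde v-v\|_r\le C_0\|\tilde\rho-\rho\|_{L^1}$ for every $r\le20$. The $L^1$ norm is taken over a period cell.
\end{lemma}

\begin{proof}
Set $\bar\rho(z):=\int_0^1\rho\big(z_1,(1-s)\partial_2v+s\partial_2\tilde v\big)\,ds\ge1/2$. By \eqref{eq:leg}, the periodic function $f=\tilde v-v$ solves
\[
\partial_{11}f+\partial_2(\bar\rho\,\partial_2f)=(\rho-\tilde\rho)(z_1,\partial_2\tilde v)\,\partial_{22}\tilde v .
\]
The right-hand side has $L^1$ norm $A:=\|\tilde\rho-\rho\|_{L^1}$. We use the truncation argument of \cite{BG}. Subtract from $f$ its median on $Q_r$, and test the equation with the truncation $f_s$ of $f$ at the levels $\pm s$. This gives $\int|\nabla f_s|^2\le2sA$. By the Sobolev-Poincar\'e inequality the mean of $f_s^4$ on $Q_r$ is at most $C_0s^2A^2$. Hence $|Q_r\cap\{|f|>s\}|\le C_0A^2s^{-2}|Q_r|$, and we integrate in $s$.
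\end{proof}

A \emph{frame of level $j$} is a system of coordinates $\xi$ of the form
\[
y=\big(\ell^j\xi_1,\ \beta_j\ell^j\xi_1+\ell^{pj}\xi_2\big),\qquad\beta_j\in\R,\quad\beta_0=0 .
\]
In these coordinates $\rho$ has potential $\Phi^{(j)}:=\ell^{-(p+1)j}\Phi$, whose partial Legendre transform is
\[
v^{(j)}(z)=\ell^{-(p+1)j}\big(v(\ell^jz)-\beta_j\ell^{2j}z_1z_2\big).
\]
The field $-J\nabla\Phi$ becomes $-J\nabla\Phi^{(j)}$. When we work in a given frame we drop the superscript, and we measure lengths, areas and masses in that frame. We set
\[
D_j(\rho):=\|v^{(j)}-v_0\|_{20},
\]
and call $\rho$ \emph{round at level $j$} if $D_j(\rho)\le\delta$. Concave-convex functions which converge to $v_0$ in $L^1$ converge locally in $C^1$. So for small $\delta$, roundness implies
\begin{equation}\label{eq:round}
|\nabla v-\nabla v_0|\le\tfrac1{100}\ \text{ for }z\in Q_{19},\qquad
|z-\xi|\le|\nabla\Phi-\xi|\le\tfrac1{100}\ \text{ for }\xi\in Q_{18}.
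\end{equation}

Frames $\xi$ and $\xi'$ of levels $j$ and $j+1$ are related by $\xi=(\ell\xi_1',\sigma\ell\xi_1'+\ell^p\xi_2')$ for some \emph{slope} $\sigma$. If a density is round at both levels, then \eqref{eq:round} at $z=(10\ell,0)$ gives
\begin{equation}\label{eq:slope}
\ell|\sigma|\le1/500 .
\end{equation}
In particular the square $Q_{20}$ of level $j+1$ lies in the ball $B_1$ of level $j$.

The next two lemmas are stated in a fixed frame of level $i$. We measure the inverse of $\partial_{22}\Phi$ near the origin by
\[
\alpha(\rho):=(\partial_{22}v*\varphi_\ell)(0).
\]

\begin{lemma}[A new round level]\label{lem:new}
Assume that $\nu\ge0$ in $B_{d/2}$, that $\nu(B_{d/2})\le10m$, and that $\alpha(\rho)=\ell^{p-1}$. Then $D_{i+1}(\rho)\le C_0M$ in the frame of slope $\sigma:=(\partial_{12}v*\varphi_\ell)(0)$.
\end{lemma}

\begin{proof}
In the new frame $\nu(B_R)\le10M$ with $R=1/(2M)$. Write $v=h+N$ in $B_R$, where $N$ is the potential of $\nu|_{B_R}$ and $h$ is even and harmonic. By \eqref{eq:pot}, $\|N\|_{20}+|\nabla^2N*\varphi_1|\le C_0M$. The mean value property and the choice of the frame give $|\nabla^2h(0)-\nabla^2v_0|\le C_0M$. Since $\partial_{22}v\ge0$, we also have $\partial_{22}h\ge-C_0M$ in $B_{R-1}$. Harnack's inequality yields $|\nabla\partial_{22}h|\le C_0/R$ in $B_{30}$. As $h$ is harmonic, this controls all its third derivatives, so $\|h-v_0\|_{20}\le C_0M$.
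\end{proof}

\begin{lemma}[Two concentrated masses]\label{lem:gain}
Let $\rho$ be round at level $i$, with $\rho\ge1$ in $Q_1$. Let $\xi^s:=(d,s)$. Assume that $\rho-1$ has integral at least $M/2$ on $B_\eta(\xi^s)$, and at most $10m$ on $Q_1\setminus(B_\eta(\xi^s)\cup B_\eta(-\xi^s))$. Then
\[
\alpha(\rho)\ge\tfrac12\quad\text{if }s\ge1,\qquad\qquad\alpha(\rho)<\ell^{p-1}\quad\text{if }s=0 .
\]
\end{lemma}

\begin{proof}
If $s\ge1$, then $\nu(B_{1/2})\le10m$ by \eqref{eq:round}. Write $v=h+N$ in $B_{1/2}$ as above. Then $\|h-v_0\|_{1/4}\le C_0(\delta+m)$, so $\alpha(\rho)\ge1-C_0(\delta+m\ell^{-2})\ge1/2$.

Now let $s=0$. Below, $o(1)$ refers to $\ell\to0$ with $M$ fixed.

\emph{Step 1: The image of one mass.} The set $\mathcal K:=\nabla\Phi(B_\eta(\xi^0))\subset B_1$ has area at least $M/2$, and
\begin{equation}\label{eq:sub}
\Phi(\xi)\ge\Phi(\xi^0)+x\cdot(\xi-\xi^0)-C_0\eta\qquad\forall\,x\in\mathcal K,\ \xi\in\R^2 .
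\end{equation}
Taking $\xi=-\xi^0$ shows that $\mathcal K\subset\{x_1\ge-C_0\eta/d\}$. Let $\hat{\mathcal K}$ be the convex hull of $\mathcal K\cup(-\mathcal K)$. It is symmetric and lies in $B_1$, so it contains $B_{M/8}$. By \eqref{eq:sub} and symmetry, $\Phi(\xi)-\Phi(0)\ge x\cdot\xi-C_0d$ for all $x\in\hat{\mathcal K}$. Hence
\[
\Phi(\xi)-\Phi(0)-x\cdot\xi\ge\tfrac18M\sqrt d\,|\xi|-C_0d\qquad\forall\,x\in(1-\sqrt d)\hat{\mathcal K}.
\]
The left-hand side vanishes at $\xi=0$, so it has its minimum in a ball of radius $C_0\sqrt d/M=o(1)$. The image of this ball under $\nabla\Phi$ therefore contains $(1-\sqrt d)\hat{\mathcal K}$. By assumption that image has area $2|\mathcal K|+o(1)$. So $|\hat{\mathcal K}|\le2|\mathcal K|+o(1)$, and $\mathcal K$ fills $\hat{\mathcal K}\cap\{x_1>0\}$ up to an area $o(1)$. In particular $\mathcal K$ meets both $\{x_2>M/16\}$ and $\{x_2<-M/16\}$. By \eqref{eq:sub},
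\[
\Phi(d,\xi_2)\ge\Phi(\xi^0)+\tfrac1{16}M|\xi_2|-C_0\eta .
\]

\emph{Step 2: Decay in a narrow rectangle.} Normalize $\Phi(\xi^0)=0$. The last inequality gives $|v(\pm d,z_2)|\le C_0\eta$ for $|z_2|\le M/16$. So $|v|\le C_0\eta$ on the vertical sides of
\[
\mathcal R:=\{|z_1|<d-\eta,\ |z_2|<M/16\}.
\]
Also $|v|\le C_0$ in $\mathcal R$ and $\nu(\mathcal R)\le10m$. Write $v=h+G$, where $G$ is the Green potential of $\nu$ in $\mathcal R$. The Green function of a rectangle has gradient at most $C_0/|z-z'|$, so $|\partial_{22}G*\varphi_\ell(0)|\le C_0m\ell^{-2}$. Comparing $h$ with $C_0\eta$ plus a multiple of $\cos(z_1/d)\cosh(z_2/d)$, we get $|h|\le C_0(\eta+e^{-M/(16d)})$ in $B_\ell$. Therefore
\[
\alpha(\rho)\le C_0\ell^{-2}\big(M\ell^{p+1}+\ell^{p+2}+e^{-M^2/(16\ell)}\big)<\ell^{p-1},
\]
if first $M$ and then $\ell$ are chosen small.
\end{proof}

We turn to densities which depend on time. Suppose that $\partial_t\rho+\nabla\cdot(\rho\zeta)=0$ with $\nabla\cdot\zeta=0$. Then
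\begin{equation}\label{eq:lin}
\nabla\cdot\big(\cof\nabla^2\Phi\,\nabla\partial_t\Phi\big)=-\nabla\cdot\big((\rho-1)\zeta\big).
\end{equation}
We have $\partial_tv=-\partial_t\Phi$ at corresponding points. Changing variables in the weak form of \eqref{eq:lin} gives
\begin{equation}\label{eq:linz}
\mathcal L\,\partial_tv=\nabla\cdot F,\qquad F:=(\rho-1)\big(\zeta_1\partial_{22}v,\ \zeta_2-\zeta_1\partial_{12}v\big).
\end{equation}
Both equations hold in every frame. The point of the next estimate is that the loss at each level is a fixed power of $\ell$, whatever the ellipticity constant $\Gamma$.

\begin{proposition}[Time regularity of thin sections]\label{prop:time}
There exists $\theta_0=\theta_0(k)>0$ such that the following holds. Fix frames of levels $0,\dots,i$, and assume that at some time:
\begin{enumerate}
\item[(i)] for every $j\le i$, $\rho$ is round at level $j$, and $|\zeta|\le30$ in $Q_{18}$ in the frame of level $j$;
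\item[(ii)] for every $j<i$, the set $\{\rho\ne1\}\cap\{4<|\xi|<6\}$ has area at most $\theta_0$ in the frame of level $j$.
\end{enumerate}
Then at that time $\|\partial_tv^{(j)}\|_{20}\le C\ell^{-2j}\big(1+\|\partial_tv^{(0)}\|_{20}\big)$ for every $j\le i$.
\end{proposition}

\begin{proof}
Let $A_j:=\|\partial_tv^{(j)}\|_{10}$. We prove that for some $\Lambda=\Lambda(k)$,
\begin{equation}\label{eq:rec}
A_{j+1}\le C_0\ell^{-1}(A_j+\Lambda)\qquad\forall\,j<i .
\end{equation}
This is enough, because $\ell$ is small and $\|\partial_tv^{(j+1)}\|_{20}\le CA_j$ by scaling. We work in the frame of level $j$. Let $\omega$ be $\partial_tv/(A_j+\Lambda)$ minus a constant, chosen so that $|\omega|$ has mean at most $1$ on $Q_{10}$. By Meyers' estimate $\|F\|_{L^q(Q_{10})}\le C$.

\emph{Step 1: Approximation on a circle.} We claim that, if $\theta_0$ is small and $\Lambda$ is large, there is an even function $\omega_*$ on the circle $\{|\xi|=5\}$ with
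\[
\|\omega_*\|_{C^2}\le C_0,\qquad|\omega-\omega_*|\le\ell^p .
\]
Consider any sequence of such configurations with $\theta_0\to0$ and $\Lambda\to\infty$. By \eqref{eq:round}, \eqref{eq:linz} and \cite[Theorem 8.24]{GT}, along a subsequence $v_n-v_n(0)\to v$ and $\omega_n\to\omega_*$ uniformly for $z\in Q_9$. By (ii), $v$ is harmonic in $\{4.1<|z|<5.9\}$. Using \eqref{eq:round} we get $\partial_{22}v\ge1/2$ in $\{4.5<|z|<5.5\}$, with absolute bounds on the derivatives of $v$. So the limit $\Phi$ of the potentials is smooth in $\{4.6<|\xi|<5.4\}$, with absolute bounds. There $\nabla\Phi_n\to\nabla\Phi$, and hence $\omega_n\to\omega_*$ also as functions of $\xi$, locally uniformly.

In dimension two the cofactor matrix is linear, so $\cof\nabla^2\Phi_n\rightharpoonup\cof\nabla^2\Phi$ as measures. It is also divergence free. We may thus pass to the limit in \eqref{eq:lin} and obtain $\int\omega_*\cof\nabla^2\Phi:\nabla^2f\,d\xi=0$ for all test functions $f$ in this annulus. So $\omega_*$ is smooth there, and harmonic in the variable $z$. Its $L^1$ norm is at most $C_0$, which gives the $C^2$ bound on the circle. The claim follows.

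\emph{Step 2: A gradient bound.} Let $\omega_1$ solve
\[
\cof\nabla^2\Phi:\nabla^2\omega_1=0\ \text{ in }\{|\xi|<5\},\qquad\omega_1=\omega_*\ \text{ on }\{|\xi|=5\}.
\]
It is even, and $\mathcal L\omega_1=0$ in the variable $z$. By the maximum principle \cite[Theorem 8.16]{GT}, $|\omega-\omega_1|\le\ell^p+C/\Lambda\le2\ell^p$ for large $\Lambda$.

We now use Rad\'o's estimate \cite[Section 12.4]{GT}: in a planar disc, a solution of an elliptic equation $a_{11}f_{11}+2a_{12}f_{12}+a_{22}f_{22}=0$ has gradient bounded by a multiple of the $C^2$ norm of its boundary values. The constant does not depend on the coefficients or on their ellipticity. Hence $|\nabla_\xi\omega_1|\le C_0$. In the variable $z$ this gives $|\partial_2\omega_1|\le C_0\,\partial_{22}v$.

\emph{Step 3: Passing to the next level.} By \eqref{eq:leg}, and by \eqref{eq:round} at level $j+1$,
\[
\int_{Q_{10\ell}}\rho\,|\partial_2\omega_1|\,dz\le-C_0\int_{Q_{10\ell}}\partial_{11}v\,dz\le C_0\ell^{p+1}.
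\]
Let $\bar\omega(z_1):=\int\omega_1(z)\kappa(z_2)\,dz_2$, where $\kappa$ is an even mollifier at scale $\ell$. The last inequality shows that $|\omega_1-\bar\omega|$ has mean at most $C_0\ell^p$ on $Q_{10\ell}$. From $\mathcal L\omega_1=0$ we get $\bar\omega''=\int\rho\,\partial_2\omega_1\,\kappa'\,dz_2$, so $\|\bar\omega''\|_{L^1(-10\ell,10\ell)}\le C_0\ell^{p-1}$. As $\bar\omega$ is even, its oscillation on this interval is at most $C_0\ell^p$. Altogether $\|\omega\|_{10\ell}\le C_0\ell^p$. Multiplying by $\ell^{-p-1}(A_j+\Lambda)$ gives \eqref{eq:rec}.
\end{proof}

\section{The dual problem and the motion of a thin filament}\label{sec:dual}

We work on the torus $\R^2/L\Z^2$ and rescale at the end. The following statement is due to Loeper \cite{Lo} when $g=0$. His proofs, a fixed point argument for existence and a Gronwall estimate on the flows for uniqueness, are unchanged when a given smooth divergence-free field is added to $U_t$.

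\begin{theorem}[Local solutions of \eqref{eq:dual}]\label{thm:local}
Let $g$ be smooth, and let $\rho_0$ be smooth, positive and of mean one. Then \eqref{eq:dual} has a smooth solution on a maximal interval $[0,T)$, unique up to adding a function of time to $P^*$. If $T<\infty$, then $\sup_{t<T}\|\nabla^2P_t^*\|_{L^\infty}=\infty$.
\end{theorem}

For the last assertion, note that a bounded Hessian makes $\rho_t$ uniformly Lipschitz. Then $U_t$ is bounded in $C^{1,\beta}$ by \cite{Ca}. Alternating between the transport equation and Schauder estimates bounds all derivatives up to time $T$, so the solution continues.

Our $\rho_0$ and $g_t$ will be even, and then so is $\rho_t$. From now on we use rotating coordinates: we replace $\rho_t$ by $\rho_t(e^{tJ}\cdot)$, whose potential is $\Phi_t:=P_t^*(e^{tJ}\cdot)$. In these coordinates $U_t$ becomes
\begin{equation}\label{eq:W}
W_t:=-J\nabla\Phi_t=(z_2,\partial_1v_t),
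\end{equation}
and this formula holds in every frame. All densities below are periodic extensions of $1+\rho^+-\rho^-$, where $\rho^\pm\ge0$ and
\begin{equation}\label{eq:supp}
\supp\rho^+\subset\{|y_1|<12,\ |y_2|<L/10\},\qquad\supp\rho^-\subset\{30<|y_1|<50,\ |y_2|<10\}.
\end{equation}
We call $\rho^+$ the \emph{filament}, and \emph{mass} means integral of $\rho^+$. The part $\rho^-$ only serves to make the mean equal to one.

The stirring is a sequence of \emph{kicks}. Let $f$ be smooth, odd and supported in $[-1,1]$, and let $\vartheta(t)$ increase smoothly from $0$ to $1$ during a time interval. The kick of profile $f$ at level $i$ has stream function
\begin{equation}\label{eq:kick}
\vartheta'(t)\,\ell^{(p+1)i}\,\psi_L(y_2)\int_{-\infty}^{y_1/\ell^i}f(x)\,dx ,
\end{equation}
where $\psi_L$ is even, equals $1$ on $[-L/8,L/8]$ and vanishes outside $[-L/4,L/4]$. Near the filament, in the frame of level $i$, it adds the velocity $(0,\vartheta'(t)f(\xi_1))$. It does not act on $\rho^-$.

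Let us describe the shape of the filament. Put $\theta:=20^{-p}\min\{\theta_0,\ell^{2p}\}$. Take a smooth function $0\le\mu^0\le C_0/\eta$ of integral $M$, supported in $(d-\eta/4,d+\eta/4)$, and define
\begin{equation}\label{eq:mu}
\mu(x):=\theta|x|^p+\sum_{j\in\Z}\ell^{pj}\mu^0(|x|/\ell^j),\qquad\text{so that }\ \mu(\ell x)=\ell^p\mu(x).
\end{equation}
The $j$-th term of the sum is the \emph{$j$-th pair}. Only the pairs $j\ge0$ meet $[-11,11]$. Fix a smooth positive even function $\mu_1$ which equals $\mu$ for $|x|\ge1$ and has the same integral as $\mu$ on $[-1,1]$. Fix also a smooth odd function $\chi$ supported in $\{d/2<|x|<2d\}$, with $|\chi|\le1$ and $\chi=1$ on $[3d/4,3d/2]$. If $w$ is a positive integer power of $\ell$, we set
\[
\mu_w(x):=w^p\mu_1(x/w),\qquad n_w:=\frac{\mu_w}{2(\Gamma-1)},\qquad
b_w(x):=\sum_{j\ge0,\ \ell^j\ge w}\ell^{p(j-1)}\chi(x/\ell^j).
\]
These are the mass per unit length, the half-thickness and the center line. We have $\mu_w=\mu$ for $|x|\ge w$, and on $[-11,11]$
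\begin{equation}\label{eq:n}
c(|x|+w)^p\le n_w\le C(|x|+w)^p,\qquad|n_w'|\le\frac{Cn_w}{|x|+w},\qquad\|b_w\|_{C^p}\le C .
\end{equation}

\begin{definition}\label{def:state}
A density is in the \emph{state} $(i,w,\e)$ if there are frames of levels $0,\dots,i$ such that:
\begin{enumerate}
\item[(S1)] $D_j(\rho)\le\frac\delta2(1-2^{j-i-1})$ for all $j\le i$;
\item[(S2)] for all $j<i$, the set $\{\rho\ne1\}\cap\{3-2^{j-i}<|\xi|<7+2^{j-i}\}$ has area at most $\theta_0$ in the frame of level $j$;
\item[(S3)] in the frame of level $i$, for $|\xi_1|\le10$,
\[
\rho^+=\Gamma-1\ \text{ if }|\xi_2-b(\xi_1)|\le(1-\e)n_w(\xi_1),\qquad
\rho^+=0\ \text{ if }|\xi_2-b(\xi_1)|\ge(1+\e)n_w(\xi_1),
\]
where $b=b_w+e$, and $e$ is smooth and odd with $|e^{(a)}|\le w^{1-a}$ for $0\le a\le K+1$.
\end{enumerate}
\end{definition}

In the rest of this section we use the frame of level $i$, unless we say otherwise. The pair $0$ sits at $\pm(d,\ell^{-p})$. For $0\le s\le\ell^{-p}$, let $\rho^s$ be obtained by moving the filament with the shear $\xi_2\mapsto\xi_2-(\ell^{-p}-s)\chi(\xi_1)$. This brings the pair $0$ to $\pm(d,s)$.

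\begin{lemma}[Choice of the next frame]\label{lem:frame}
Let $\rho$ be in the state $(i,w,\e)$, with $w\le\eta/4$ and $\e\le\ell^{p+1}$. Then there are $s_*\in(0,1)$ and a frame of level $i+1$, whose slope $\sigma$ satisfies \eqref{eq:slope}, such that for $s_*\le s\le\ell^{-p}$ and $j\le i$
\[
D_j(\rho^s)\le D_j(\rho)+C_0M\ell^{i-j},\qquad\alpha(\rho^s)\ge\ell^{p-1},\qquad D_{i+1}(\rho^{s_*})\le C_0M .
\]
\end{lemma}

\begin{proof}
The part of the filament of $\rho^s$ with $|\xi_1-d|\le\eta/4$ lies in $B_\eta(\xi^s)$ and has mass between $M/2$ and $2M$. Apart from this part and its opposite, the mass in $\{|\xi_1|\le10\}$ is at most $10m$. The shear moves a mass at most $C_0M$, so the first inequality follows from Lemma~\ref{lem:L1}, for all $s\in[0,\ell^{-p}]$. In particular $\rho^s$ is round at level $i$. By the same lemma $\alpha(\rho^s)$ is continuous in $s$. By Lemma~\ref{lem:gain} there is a largest $s_*$ with $\alpha(\rho^{s_*})=\ell^{p-1}$, and $s_*\in(0,1)$. We apply Lemma~\ref{lem:new} to $\rho^{s_*}$.
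\end{proof}

We now describe the \emph{stage} $i$ of the evolution. We assume that $i\ge i_0$, where $i_0$ is large depending on $k$, and we put
\[
\tau:=\ell^{8i},\qquad w:=\tau^2 .
\]
At the initial time $t_i$ of the stage the solution is in the state $(i,w,\e)$, with $\e\le\ell^{p+1}$. We apply Lemma~\ref{lem:frame} to $\rho:=\rho_{t_i}$. The stage consists of four consecutive phases:
\begin{enumerate}
\item[1.] a kick of profile $f_1:=-(\ell^{-p}-s_*)\chi$, which ends at a time $t'$;
\item[2.] a kick of profile $f_2$;
\item[3.] a free motion, with $g=0$, of duration $\tau$;
\item[4.] a kick of profile $f_4$.
\end{enumerate}
Each kick lasts $w^7$, and $\vartheta$ is a rescaled copy of a fixed function. So the stage ends at $t_{i+1}:=t_i+\tau+3w^7$. The profiles $f_2$ and $f_4$ will be chosen at the beginning of their phases, and they will satisfy
\begin{equation}\label{eq:f}
\supp f_2\subset[-w,w],\quad|f_2|\le C\tau,\qquad\supp f_4\subset[-20\ell,20\ell],\quad|f_4|\le1/10 .
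\end{equation}
The next two lemmas hold as long as the solution is smooth and the profiles used so far satisfy \eqref{eq:f}.

\begin{lemma}[Persistence of the frames]\label{lem:crude}
During the stage the following hold:
\begin{enumerate}
\item[(i)] $D_j(\rho_t)\le D_j(\rho_{t_i})+C_0M\ell^{i-j}$ for $j\le i$, and $\alpha(\rho_t)\ge\ell^{p-1}/2$;
\item[(ii)] $D_{i+1}(\rho_t)\le C_0M$ for $t\ge t'$;
\item[(iii)] $\|v_t-v_{t'}\|_{20}\le C\tau^{3/4}$ during phases 2 and 3;
\item[(iv)] $|W_t|\le C$ in $\{|\xi_1|\le11,\ |\xi_2|\le2\ell^{-p}\}$;
\item[(v)] for $j<i$, the bound in {\rm(S2)} holds with $i$ replaced by $i+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may assume that $\rho_t$ is round at all levels $j\le i$, since (i) and (S1) improve this assumption. Then $|W_t|\le30$ in $Q_{18}$ in each of these frames. The bound at level $i-1$ gives (iv). The kicks act only on particles of the filament in $\{|\xi_1|\le2d,\ |\xi_2|\le\frac32\ell^{-p}\}$. By \eqref{eq:slope}, this set lies in the ball $B_2$ of every level $j<i$. So in the annuli of (S2) the filament is moved by $W_t$ alone, over a distance at most $60\tau$. This proves (v).

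Let $\tilde\rho$ be either $\rho^s$, with $s_*\le s\le\ell^{-p}$, or $\rho_{t'}$. Let $\tilde\rho_t$ be obtained by transporting $\tilde\rho$ with the field $W_t$ of the true solution and no stirring, from the time $t_i$ or $t'$ respectively. We claim that
\begin{equation}\label{eq:aux}
\|\tilde v_t^{(j)}-\tilde v^{(j)}\|_{20}\le C\tau\ell^{-2j}\le C\tau^{3/4}\qquad\forall\,j\le i .
\end{equation}
In the non-rotating coordinates, $\tilde\rho_t$ is transported by the periodic field $U_t$, and $|U_t|\le L$. There \eqref{eq:linz} is an equation on a torus with $\|F\|_{L^q}\le C$. By the energy estimate and \cite[Theorem 8.24]{GT}, the time derivative of the potential has oscillation at most $C$. Rotating adds a locally bounded term, so $\|\partial_t\tilde v_t^{(0)}\|_{20}\le C$. Hypothesis (ii) of Proposition~\ref{prop:time} holds for $\tilde\rho_t$ by the argument used for (v). Hence \eqref{eq:aux} holds as long as $\tilde\rho_t$ is round at all levels $j\le i$. As $D_j(\tilde\rho)\le3\delta/4$, it holds throughout the stage.

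Let $s(t):=\ell^{-p}-\vartheta(t)(\ell^{-p}-s_*)$ in phase 1, and $s(t):=s_*$ afterwards. Fix $t$ and take $\tilde\rho=\rho^{s(t)}$. Then
\begin{equation}\label{eq:close}
\|\rho_t-\tilde\rho_t\|_{L^1}\le C_0m .
\end{equation}
To see this, split $\rho_{t_i}-1$ into three parts. The particles with $|\xi_1|>1$ have the same trajectories in both evolutions. Those with $|\xi_1|\le1$ and $||\xi_1|-d|>\eta/4$ have mass at most $10m$. The remaining particles are, in both evolutions, within $C\tau$ of their position in $\rho^{s(t)}$. They give two functions with values in $[0,\Gamma-1]$, with the same integral, supported in a common set. By (S3), the area of this set times $\Gamma-1$ exceeds that integral by at most $C_0\e M+C\tau\le C_0m$. This proves \eqref{eq:close}.

Now (i) and (ii) follow from \eqref{eq:aux}, \eqref{eq:close} and Lemmas~\ref{lem:L1} and \ref{lem:frame}. For example,
\[
|\alpha(\rho_t)-\alpha(\rho^{s(t)})|\le C_0m\ell^{-2}+C\tau^{3/4}\le\ell^{p-1}/2 .
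\]
For (iii) take $\tilde\rho=\rho_{t'}$. The second kick acts on a mass at most $Cw^{p+1}$, so $\|\rho_t-\tilde\rho_t\|_{L^1}\le Cw^{p+1}$ during phases 2 and 3. We conclude by \eqref{eq:aux} and Lemma~\ref{lem:L1}.
\end{proof}

We have no useful bound on $\nabla W_t$ inside the filament. Instead we approximate $W_t$ by a regular field, with an error close to the thickness of the filament.

\begin{lemma}[The velocity near the filament]\label{lem:vel}
Suppose that at a time $t$ of the stage the part of the filament with $|\xi_1|\le1$ lies in $\{|\xi_2-b(\xi_1)|\le2n(\xi_1)\}$. Here $b$ is smooth, $c\,n_w\le n\le Cn_w$, and $n=n_w$ for $|\xi_1|\ge w$. Then there is a smooth odd field $\bar W_t$, depending only on $\rho_t$ and continuously on $t$, with $\|\bar W_t\|_{C^{K+1}(\R^2)}\le C$ and the following properties.
\begin{enumerate}
\item[(i)] $|W_t-\bar W_t|(\xi)\le Cn(\xi_1)|\log w|$ for all $\xi$ in a ball $B_c$.
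\item[(ii)] If moreover $|\xi_1|\le2w$, and $|b'|\ge S\ge1$ on $[\xi_1-5w^2,\xi_1+5w^2]$, then
\[
|W_t-\bar W_t|(\xi)\le CS^{-\gamma}n(\xi_1)|\log w| .
\]
\item[(iii)] The number $\lambda(t):=\partial_2\bar W_{t,1}(0)$ lies in $[c,C]$. If the assumption holds at $t'$ and at a time $t$ of phase 2 or 3, then $\lambda(t)=\lambda(t')+O(\tau^{1/8})$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: The regular field.} Write $v=h+N$ in $B_{d/2}$, where $N$ is the potential of $\nu|_{B_{d/2}}$. By \eqref{eq:round}, the derivatives of $h$ of order $1,\dots,K+2$ are bounded by $C$ in $B_{d/4}$. The measure $\nu|_{B_{d/2}}$ comes from the part of the filament in $\{|\xi_1|<d/2,\ |\xi_2|<1/2\}$. This excludes the pair $0$. It also excludes the pair $1$, which stays in $\{|\xi_2|\ge4/5\}$ by \eqref{eq:f}. The projection of this measure on the first axis has density at most $4(\Gamma-1)n\le C(|z_1|+w)^p$.

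Let $R=R(k)$ be small, let $z\in Q_{2R}$, and let $r(z):=z_1^2+w^2\le r\le R$. Splitting the integral in \eqref{eq:pot} at $|z_1'-z_1|=|z_1|+w$, we obtain
\begin{equation}\label{eq:Z}
|\nabla^a_{z,r}(\nabla v*\varphi_r)(z)|\le C+C(|z_1|+w)^{p-2a}\le C\qquad\text{for }1\le a\le K+1 .
\end{equation}
For $a=1$ we need a finer bound on that integral. The region $|z_1'|\le5R$ contributes at most $CR$. The rest contributes at most
\[
C_0\Big(\theta+d^{-2}\sum_{j\ge2}\ell^{(p-1)j}\Big)\le C_0\ell^{2p-4}.
\]
The same holds for $z=0$ and $r=\ell$. By Lemma~\ref{lem:crude}(i), if $R$ is small enough,
\begin{equation}\label{eq:low}
(\partial_{22}v*\varphi_r)(z)\ge\alpha(\rho_t)-C_0\ell^{2p-4}-CR\ge\ell^{p-1}/4 .
\end{equation}

Set $Z(z):=(\nabla v*\varphi_{r(z)})(z)$. By \eqref{eq:Z} and \eqref{eq:low}, the odd map $z\mapsto(z_1,Z_2(z))$ is a diffeomorphism of $Q_R$ onto a set containing a ball $B_{2c}$. Its inverse is bounded in $C^{K+1}$. In analogy with \eqref{eq:leg} and \eqref{eq:W} we define
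\[
\bar W_t\big(z_1,Z_2(z)\big):=\big(z_2,Z_1(z)\big),
\]
and multiply by a fixed even cut-off supported in $B_{2c}$ and equal to $1$ in $B_c$.

We have $1/\lambda(t)=(\partial_{22}v_t*\varphi_{w^2})(0)$, so $\lambda(t)\in[c,C]$. By \eqref{eq:Z}, replacing the radius $w^2$ by $r=\tau^{1/8}$ changes this quantity by $O(\tau^{1/8})$. By Lemma~\ref{lem:crude}(iii), $|\partial_{22}(v_t-v_{t'})*\varphi_r|\le Cr^{-4}\tau^{3/4}=C\tau^{1/4}$ at the origin. This proves (iii).

\emph{Step 2: The error.} Let $z\in Q_{2R}$, $r=r(z)$ and $n=n(z_1)$. All balls in this step and the next are centered at $z$. By the mean value property, only the measure in $B_r$ contributes to $\nabla v-Z$, so
\begin{equation}\label{eq:err}
|\nabla v-Z|(z)\le C\int_{B_r}\frac{d\nu(z')}{|z-z'|}=C\,\frac{\nu(B_r)}r+C\int_0^r\frac{\nu(B_\varrho)}{\varrho^2}\,d\varrho .
\end{equation}
For $\varrho\le r$, the bound on the projection gives $\nu(B_\varrho)\le Cn\varrho$. Integrating $\nu\le\Gamma\partial_{22}v$ on vertical segments gives $\nu(B_\varrho)\le C\varrho\osc_{B_\varrho}\partial_2v\le C\varrho^{1+\gamma}$. Since $n\ge cw^p$, we obtain
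\begin{equation}\label{eq:err2}
|\nabla v-Z|(z)\le Cn|\log w| .
\end{equation}
As $\partial_2v$ is increasing in $z_2$, \eqref{eq:low} and the bound $|\nabla v-Z|\le Cn|\log n|$, which follows from the same two estimates, show that $z(\xi)\in Q_R$ for $\xi\in B_c$, if $c$ is small. By \eqref{eq:Z} and \eqref{eq:low} we then have $|W_t-\bar W_t|(\xi)\le C|\nabla v-Z|(z(\xi))$. This proves (i).

\emph{Step 3: Steep parts.} Under the assumptions of (ii), $\varrho_0:=n|\log w|\le r\le5w^2$. Let $\varrho_0\le\varrho\le r$. By \eqref{eq:Z} and \eqref{eq:err2}, the function $\xi_2=\partial_2v$ has oscillation at most $C\varrho$ in $B_\varrho$. So $b(z_1')$ varies by at most $C\varrho$ on $B_\varrho\cap\supp\nu$. This set therefore lies in a vertical strip of width $C\varrho/S$, and
\[
\nu(B_\varrho)\le Cn\varrho/S\qquad\text{for }\varrho_0\le\varrho\le r .
\]
For smaller radii we use the strip found for $\varrho_0$, together with the H\"older estimate for $\partial_2v$:
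\[
\nu(B_\varrho)\le C\min\{\varrho,\varrho_0/S\}\;\varrho_0\,(\varrho/\varrho_0)^\gamma\qquad\text{for }\varrho\le\varrho_0 .
\]
Inserting these two bounds in \eqref{eq:err} gives $|\nabla v-Z|(z)\le C\varrho_0S^{-\gamma}$.
\end{proof}

\begin{proposition}[One stage]\label{prop:stage}
There is $c_*=c_*(k)>0$ such that the following holds for $i\ge i_0$. The profiles $f_2$ and $f_4$ can be chosen, at the beginning of their phases, so that
\begin{equation}\label{eq:fder}
|f_1^{(a)}|+|f_2^{(a)}|+|f_4^{(a)}|\le Cw^{-a}\qquad\text{for }0\le a\le K+1,
\end{equation}
and so that, if the solution stays smooth up to $t_{i+1}$, then $\rho_{t_{i+1}}$ is in the state $(i+1,\ell^{16}w,\e+\tau^{c_*})$.
\end{proposition}

\begin{proof}
Let $\phi$ be the increasing odd diffeomorphism of $\R$ which pushes $\mu_1$ forward to $\mu_{\ell^{17}}$. It is the identity outside $[-1,1]$, and it does not depend on $i$. For $s\in[0,1]$ put
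\[
\phi_s:=(1-s)\,\mathrm{id}+s\phi,\qquad V_s:=(\phi-\mathrm{id})\circ\phi_s^{-1}.
\]
In phase 3 we let $s$ denote the elapsed time divided by $\tau$. We define a thickness $n_t$ as follows. It equals $n_w$ in phases 1 and 2, and $n_{\ell^{17}w}$ in phase 4. In phase 3 it is the push-forward of $n_w$ under $x\mapsto w\phi_s(x/w)$. Since $w=\tau^2$,
\begin{equation}\label{eq:nt}
\partial_tn_t+\partial_x\big(\tau V_s(x/w)\,n_t\big)=0\qquad\text{in phase 3}.
\end{equation}
At all times $n_t$ satisfies the bounds in \eqref{eq:n}.

Let the graph of $b_t$ be obtained by transporting the center line of (S3) with $\bar W_t$ and the stirring. Define
\[
H:=\frac{\xi_2-b_t(\xi_1)}{n_t(\xi_1)} .
\]
We argue by continuity, assuming that $|H|\le2$ on the part of the filament with $|\xi_1|\le9$. Then Lemma~\ref{lem:vel} applies. We first show that the transported curve remains a graph, and then that $H$ is almost constant along the true trajectories. This improves the assumption.

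\emph{Step 1: The center line during a kick.} We use the variables $X=(\xi_1/w,\xi_2/\tau)$. The curve becomes the graph of $B(X_1)=b_t(wX_1)/\tau$, with $B'=\tau b_t'$, and a profile $f$ becomes $\hat f(X_1)=f(wX_1)/\tau$. The field $\bar W_t$ becomes a field of size $O(1/w)$, whose derivatives of order $1,\dots,K+1$ are $O(1/\tau)$. We call a function \emph{tame} if its derivatives of order $1,\dots,K+1$ are $O(1)$.

Suppose that $B$ and $\hat f$ are tame at the beginning of a kick. Then the curve remains a tame graph during the kick, and at the end it is the graph of
\begin{equation}\label{eq:afterkick}
B+\hat f+E,\qquad\|E\|_{C^K}\le Cw^6 .
\end{equation}
Indeed, the derivatives of order $1,\dots,K+1$ of the total field have bounded time integrals. So the position $X(x,t)$ of the point which starts at $(x,B(x))$ is tame in $x$. The kick lasts $w^7$, so in $C^{K+1}$
\[
X_1=x+O(w^6),\qquad X_2=B(x)+\int\vartheta'(t)\hat f(X_1(x,t))\,dt+O(w^6).
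\]
Eliminating $x$ gives \eqref{eq:afterkick}.

At time $t_i$ the derivatives of order $1,\dots,K+1$ of $B$ and of $\hat f_1$ are $O(\tau)$. With $\lambda:=\lambda(t')$ we choose
\[
f_2(x):=\frac\tau\lambda\,(\phi-\mathrm{id})(x/w).
\]
It satisfies \eqref{eq:f}. By \eqref{eq:afterkick}, at the end of phase 2 the function $B$ is odd and tame, and $\lambda B'=\phi'-1+O(\tau)$.

\emph{Step 2: The center line during the free motion.} In the variables $(X,s)$ the field $\bar W_t$ is odd and tame. All entries of its Jacobian matrix are $O(\tau)$, except the upper right one, which is $\partial_2\bar W_{t,1}$. By Lemma~\ref{lem:vel}(iii), on bounded sets the field differs from $(\lambda X_2,0)$ by $O(\tau^{1/8})$ in $C^1$. This linear field carries the graph of $V_0/\lambda$ to the graph of $V_s/\lambda$. Where the initial slope is $O(\tau)$, it remains $O(\tau)$. Hence the curve remains a tame graph, and
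\begin{equation}\label{eq:free}
\|\lambda B-V_s\|_{C^1([-3,3])}\le C\tau^{1/8},\qquad|B'|\le C\tau\ \text{ for }|X_1|\ge2 .
\end{equation}

Let $w':=\ell^{16}w$. Let $\psi$ be an even cut-off equal to $1$ on $[-12,12]$ and supported in $[-20,20]$. If $b$ is the center line at the end of phase 3, we choose
\[
f_4(x):=\psi(x/\ell)\big(\sigma x+\ell^pb_{w'}(x/\ell)-b(x)\big).
\]
For $|x|\le20\ell$ the points of the curve have moved by $O(\tau)$ so far, and $b_w$ is Lipschitz. So there both $b$ and $\ell^pb_{w'}(\cdot/\ell)$ equal $b_w+O(\tau)$. Hence $|f_4|\le|\sigma x|+C\tau$, and \eqref{eq:f} follows from \eqref{eq:slope}. The function $\hat f_4$ is tame. So Step 1 applies to phase 4, and \eqref{eq:fder} holds. Throughout the stage we have
\begin{equation}\label{eq:b}
|b_t'|\le C/\tau,\qquad|b_t(x)|\le C(|x|+\tau).
\end{equation}

\emph{Step 3: The thickness.} Consider a true trajectory with $|H|\le2$ and $|\xi_1|\le9.5$. If it lies outside the ball $B_c$ of Lemma~\ref{lem:vel}, then $n_t$ is bounded below there by \eqref{eq:b}. By Lemma~\ref{lem:crude}(iv), the bound of Lemma~\ref{lem:vel}(i) therefore holds all along the trajectory.

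The stirring depends only on $\xi_1$, so it cancels in the derivative of $\xi_2-b_t(\xi_1)$. Expanding $\bar W_t$ around the point $(\xi_1,b_t(\xi_1))$ we find
\[
\frac{dH}{dt}=-\mathcal A\,H+O\Big(1+(1+|b_t'|)\,n_t+(1+|b_t'|)\frac{|W_t-\bar W_t|}{n_t}\Big),
\]
where, with $\bar W_t$ and its derivative evaluated at that point,
\[
\mathcal A:=b_t'\,\partial_2\bar W_{t,1}+\frac{\partial_tn_t+\bar W_{t,1}\,n_t'}{n_t}.
\]

During a kick, $\partial_tn_t=0$. Since $b_t$ and $\bar W_t$ are odd, \eqref{eq:b} gives $|\bar W_{t,1}|\le C|\xi_1|/\tau$. So $|dH/dt|\le C|\log w|/\tau$, and $H$ changes by at most $\tau$.

Now consider phase 3. For $|\xi_1|\le2w$, \eqref{eq:free} and Lemma~\ref{lem:vel}(iii) give
\[
b_t'\,\partial_2\bar W_{t,1}=\tau^{-1}\big(V_s'(X_1)+O(\tau^{1/8})\big),\qquad\bar W_{t,1}=\tau\big(V_s(X_1)+O(\tau^{1/8})\big).
\]
The main terms of $\mathcal A$ cancel by \eqref{eq:nt}, so $\mathcal A=O(\tau^{-7/8})$. For $|\xi_1|\ge2w$ we have $\partial_tn_t=0$, $|b_t'|\le C$ and $|b_t|\le C\tau^{-7/8}|\xi_1|$. Again $\mathcal A=O(\tau^{-7/8})$. In both regions $(1+|b_t'|)n_t\le C$.

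It remains to bound the term containing $W_t-\bar W_t$. Where $|b_t'|\le\tau^{-15/16}$, it is at most $C\tau^{-15/16}|\log w|$. At any other point $|\xi_1|\le2w$, and by \eqref{eq:free} $b_t'$ varies by $O(\tau^{-7/8})$ on $[\xi_1-5w^2,\xi_1+5w^2]$. Lemma~\ref{lem:vel}(ii) applies with $S=\tau^{-1/2}$ and bounds the term by $C\tau^{-1+\gamma/2}|\log w|$.

Set $c_*:=\min\{1/32,\gamma/4\}$. We have shown that $H$ changes by at most $\tau^{c_*}/2$ over the whole stage, along trajectories followed forward or backward in time. Also $\xi_1$ changes by $O(\tau)$. As $\rho^+$ is constant along trajectories, this closes the continuity argument. For $|\xi_1|\le9$ it gives the two conditions on $\rho^+$ in (S3), with $b_t$, $n_t$ and $\e+\tau^{c_*}/2$ in place of $b$, $n_w$ and $\e$.

\emph{Step 4: The new state.} Condition (S1) follows from Lemma~\ref{lem:crude}(i) and (ii), if $M$ is small compared with $\delta$. For $j<i$, condition (S2) is Lemma~\ref{lem:crude}(v). At time $t_{i+1}$ the part of the filament with $|\xi_1|\le8$ lies in $\{|\xi_2|\le3/2\}$. So it meets $\{2<|\xi|<8\}$ only where $|\xi_1|\ge1$, in a set of area at most $20^p\theta\le\theta_0$. This is (S2) for $j=i$.

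By \eqref{eq:afterkick}, for $|x|\le12\ell$ the final center line is
\[
\sigma x+\ell^pb_{w'}(x/\ell)+\tau E(x/w),\qquad\|E\|_{C^K}\le Cw^6 .
\]
To recover the lost derivative, let $\tilde E$ be the convolution of $E$ with an even kernel at scale $w^4$, of integral one and with vanishing moments of order $1,\dots,K-1$. Then
\[
|E-\tilde E|\le Cw^{4K},\qquad\|\tilde E\|_{C^{K+1}}\le Cw^2 .
\]
Since $n_t\ge cw^{3K}$, replacing $E$ by $\tilde E$ changes $H$ by less than $\tau^{c_*}/2$. In the frame of level $i+1$ the thickness is $n_{w'}$ and the center line is $b_{w'}+e$, where $e(x)=\ell^{-p}\tau\tilde E(\ell x/w)$. For $0\le a\le K+1$ we have $|e^{(a)}|\le Cw^{2-a}\le(w')^{1-a}$. This is (S3).
\end{proof}

\section{Existence of a singular solution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $i_0$ be large, depending on $k$ and $\e_0$, and let $\e:=\ell^{p+1}/2$.

We first construct the initial datum. Take a smooth even function $0\le\rho^+\le\Gamma-1$ which satisfies (S3) at level $0$ with $w=\ell^{17i_0}$ and $e=0$, and cut it off in $\{10\le|y_1|\le11\}$. Its mass is at most $C_0M$. Take a smooth even $0\le\rho^-\le1/2$ with the same integral, supported in $\{35\le|y_1|\le45,\ |y_2|\le5\}$. Comparing with the constant density by Lemma~\ref{lem:L1}, we get $D_0\le C_0M\le\delta/4$. So this density is in the state $(0,\ell^{17i_0},\e)$.

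Let $\rho$ be in the state $(i,w,\e)$, with $e=0$ and $w\le\eta/4$. Take $\rho^{s_*}$ and $\sigma$ from Lemma~\ref{lem:frame}, and move the filament of $\rho^{s_*}$ with the shear $\xi_2\mapsto\xi_2+\sigma\xi_1\psi(\xi_1/\ell)$. The result is in the state $(i+1,w/\ell,\e)$, again with $e=0$. Indeed, the last shear moves a mass at most $10m$, so (S1) follows from Lemmas~\ref{lem:frame} and \ref{lem:L1}. The two shears do not change the density in the annuli of the levels $j<i$, and (S2) for $j=i$ follows as in Step 4 above. Condition (S3) holds by the definitions of $n_w$ and $b_w$. Repeating this $i_0$ times, we obtain a smooth density $\rho_0$ in the state $(i_0,\ell^{16i_0},\e)$.

Set $t_{i_0}:=0$, and perform the stages $i=i_0,i_0+1,\dots$ of Proposition~\ref{prop:stage} as long as the solution is smooth. For large $i_0$ we have $\sum_{i\ge i_0}\ell^{8ic_*}\le\e$, so the third parameter of the state never exceeds $\ell^{p+1}$. The times $t_i$ increase to a limit $T_\infty\le4\ell^{8i_0}<\e_0$.

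We define $g$ by writing the stream functions \eqref{eq:kick} in the non-rotating coordinates and extending them periodically. At all other times $g=0$. In stage $i$ we have $w=\ell^{16i}$ and $|\vartheta'|\le Cw^{-7}$. By \eqref{eq:fder}, each of the first $k$ derivatives of $g$, in space or time, costs at most a factor $Cw^{-7}$. Since $p=120(k+1)$, the $C^k$ norm of $g$ during stage $i$ is at most
\[
C\ell^{(p+1)i}\,w^{-7(k+1)}=C\ell^{(p+1-112(k+1))i}\le C\ell^i .
\]
Hence $g$ is of class $C^k$ for all times, it is smooth for $t<T_\infty$, and $\|g\|_{C^k}\le C\ell^{i_0}$. The supports of $\rho^\pm$ move by at most $CT_\infty$ in total, so \eqref{eq:supp} holds throughout.

There are two cases. Suppose first that the solution ceases to be smooth at a time $T<T_\infty$. We complete the kick in progress, if there is one, and set $g=0$ afterwards. Then $g\in C^\infty$, and $\nabla^2P_t^*$ is unbounded on $[0,T)$ by Theorem~\ref{thm:local}. Otherwise all stages are completed, and we set $T:=T_\infty$. Since $\rho_{t_i}$ is round at level $i$, \eqref{eq:round} gives $\partial_2\Phi^{(i)}_{t_i}(0,1)-\partial_2\Phi^{(i)}_{t_i}(0,0)\ge1/2$. Therefore
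\[
\|\nabla^2P^*_{t_i}\|_{L^\infty}\ge\tfrac12\,\ell^{-(p-1)i}\longrightarrow\infty .
\]

In both cases $\sup_{t<T}\|\nabla^2P_t^*\|_{L^\infty}=\infty$. As $1/2\le\rho_t\le\Gamma$, Caffarelli's $C^{2,\beta}$ estimate \cite{Ca,Co} shows that no H\"older norm of $\rho_t$ is bounded on $[0,T)$. If $\int_0^T\|\nabla^2P_t^*\|_{L^\infty}\,dt$ were finite, the flow of $U_t+J\nabla g_t$ would be uniformly bi-Lipschitz, because $k\ge2$. Then $\rho_t$ would be uniformly Lipschitz, a contradiction.

Finally, the functions $\rho_t(Ly)$, $L^{-2}P_t^*(Ly)$ and $L^{-2}g_t(Ly)$ solve \eqref{eq:dual} on $\T^2$. Since $L$ depends only on $k$, the $C^k$ norm of the rescaled $g$ is at most $C\ell^{i_0}\le\e_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu: \emph{Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing.} arXiv:2609.16470.

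\bibitem{ACDF1} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli: \emph{Existence of Eulerian solutions to the semigeostrophic equations in physical space: the 2-dimensional periodic case.} Comm. Partial Differential Equations \textbf{37} (2012), 2209--2227.

\bibitem{ACDF2} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli: \emph{A global existence result for the semigeostrophic equations in three dimensional convex domains.} Discrete Contin. Dyn. Syst. \textbf{34} (2014), 1251--1268; arXiv:1205.5435.

\bibitem{Ar} V. Armegioiu: \emph{The semigeostrophic--Euler limit via perturbative Monge--Amp\`ere estimates.} arXiv:2601.04797.

\bibitem{BP} K. Beauchard, E. Pozzoli: \emph{Small-time approximate controllability of bilinear Schr\"odinger equations and diffeomorphisms.} Preprint, 2024.

\bibitem{BB} J.-D. Benamou, Y. Brenier: \emph{Weak existence for the semigeostrophic equations formulated as a coupled Monge-Amp\`ere/transport problem.} SIAM J. Appl. Math. \textbf{58} (1998), 1450--1461.

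\bibitem{BG} L. Boccardo, T. Gallou\"et: \emph{Non-linear elliptic and parabolic equations involving measure data.} J. Funct. Anal. \textbf{87} (1989), 149--169.

\bibitem{Ca} L. Caffarelli: \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation.} Ann. of Math. \textbf{131} (1990), 135--150.

\bibitem{Co} D. Cordero-Erausquin: \emph{Sur le transport de mesures p\'eriodiques.} C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999), 199--202.

\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa: \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source.} Preprint, 2024.

\bibitem{Cu} M. Cullen: \emph{A mathematical theory of large-scale atmosphere/ocean flow.} Imperial College Press, 2006.

\bibitem{Fi} A. Figalli: \emph{Global existence for the semigeostrophic equations via Sobolev estimates for Monge-Amp\`ere.} CIME lecture notes, Cetraro, 2014.

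\bibitem{FJM} A. Figalli, Y. Jhaveri, C. Mooney: \emph{Nonlinear bounds in H\"older spaces for the Monge-Amp\`ere equation.} J. Funct. Anal. \textbf{270} (2016), 3808--3827.

\bibitem{GT} D. Gilbarg, N. S. Trudinger: \emph{Elliptic partial differential equations of second order.} Springer, 2001.

\bibitem{HB} B. J. Hoskins, F. P. Bretherton: \emph{Atmospheric frontogenesis models: mathematical formulation and solution.} J. Atmos. Sci. \textbf{29} (1972), 11--37.

\bibitem{Le} N. Q. Le: \emph{H\"older regularity of the 2D dual semigeostrophic equations via analysis of linearized Monge-Amp\`ere equations.} Comm. Math. Phys. \textbf{360} (2018), 271--305.

\bibitem{Lo} G. Loeper: \emph{A fully nonlinear version of the incompressible Euler equations: the semigeostrophic system.} SIAM J. Math. Anal. \textbf{38} (2006), 795--823.

\bibitem{Me} N. G. Meyers: \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations.} Ann. Scuola Norm. Sup. Pisa \textbf{17} (1963), 189--206.

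\bibitem{LW} L. Wang: \emph{Interior H\"older regularity of the linearized Monge-Amp\`ere equation.} arXiv:2405.13297.

\bibitem{Wa} X.-J. Wang: \emph{Some counterexamples to the regularity of Monge-Amp\`ere equations.} Proc. Amer. Math. Soc. \textbf{123} (1995), 841--845.

\bibitem{Yu} V. I. Yudovich: \emph{Non-stationary flows of an ideal incompressible fluid.} Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.

\bibitem{Zh} F. Zheng: \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing.} arXiv:2610.06544.

\end{thebibliography}

\end{document}
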